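\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{lem}{Lemma}
\newtheorem{propn}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathcal V}
\newcommand{\VE}{\varepsilon}
\newcommand{\lm}{\lambda}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Distance graphs in the critical dimension]{Distance graphs and sets of positive upper density in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a measurable subset of $\R^d$, $d\geq2$, of positive upper Banach density contains isometric copies of all large dilates of any $d+1$ affinely independent points. This removes the extra dimension from Bourgain's simplex theorem and includes the case of triangles in the plane. The same conclusion holds for every distance graph, of any degeneracy, whose edge lengths force no linear relation among its vertices.
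\end{abstract}
\maketitle
\setlength{\parskip}{4pt}

\section{Introduction}

\subsection{Background}

The \emph{upper Banach density} of a measurable set $A\subseteq\R^d$ is
\[\delta^*(A)=\lim_{N\to\infty}\sup_{t\in\R^d}N^{-d}\,|A\cap(t+[0,N]^d)|.\]
Replacing the supremum by an infimum gives the \emph{lower Banach density} $\delta_*(A)$.

Bourgain \cite{B} proved that if $\delta^*(A)>0$ and $d\geq k+1$, then $A$ contains isometric copies of all large dilates of any $k+1$ affinely independent points. Lyall and Magyar extended this to graphs. A \emph{distance graph} $\Gamma$ is a finite connected graph whose vertices $v_0,\dots,v_n$ are distinct points of a Euclidean space. Put
\[S_\Gamma=\{x\in(\R^d)^{n+1}:\ |x_i-x_j|=|v_i-v_j|\text{ for every edge }ij\}.\]
An \emph{isometric copy of $\lm\cdot\Gamma$} is a tuple $\lm x$, where $x\in S_\Gamma$ has distinct entries. The graph is \emph{proper $k$-degenerate} if its vertices can be ordered so that each has at most $k$ earlier neighbours and forms with them an affinely independent set.

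\begin{thm}[Lyall and Magyar \cite{LM}]\label{old}
Let $\Gamma$ be a proper $k$-degenerate distance graph with vertices in $\R^d$, where $d\geq k+1$. Every $A\subseteq\R^d$ with $\delta^*(A)>0$ contains an isometric copy of $\lm\cdot\Gamma$ for all large $\lm$. Every $A\subseteq[0,1]^d$ with $|A|>0$ contains one for all $\lm$ in an interval of length at least $\exp(-C_\Gamma|A|^{-C(n+1)})$.
\end{thm}

Two later results are closest to ours. Lyall and Magyar \cite{LM2} treated rigid products of simplices of dimensions $k_1,\dots,k_r$ when $d\geq\sum(k_i+1)$. Kova\v{c} and Predojevi\'c \cite{KP} treated hypercube graphs in the plane.

None of these results covers a $k$-dimensional simplex in $\R^k$. For equilateral triangles in the plane this is Problem G14 of \cite{CFG}, recorded as open in \cite{K}. The conclusion was known with $A$ replaced by an arbitrarily small neighbourhood of $A$, by work of Furstenberg, Katznelson and Weiss \cite{FKW} for triangles and of Ziegler \cite{Z} for all finite configurations.

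\subsection{Free Distance Graphs and Main Results}

Throughout, $d\geq2$ and all sets are measurable. We replace degeneracy by the following condition.

\begin{defn}
A distance graph $\Gamma$ is \emph{free in $\R^d$} if $S_\Gamma$ is not contained in a finite union of proper linear subspaces of $(\R^d)^{n+1}$.
\end{defn}

The \emph{Cartesian product} of distance graphs has as its vertex set the orthogonal product of their vertex sets. Its edges move one coordinate along an edge.

\begin{thm}\label{main}
Let $\Gamma$ be free in $\R^d$, or a non-degenerate triangle, or more generally a connected subgraph of a Cartesian product of such graphs.
\begin{itemize}
\item[(i)] If $A\subseteq\R^d$ and $\delta^*(A)>0$, then $A$ contains an isometric copy of $\lm\cdot\Gamma$ for all $\lm\geq\lm_0(A,\Gamma)$.
\item[(ii)] If $A\subseteq[0,1]^d$ and $|A|\geq\alpha>0$, then $A$ contains an isometric copy of $\lm\cdot\Gamma$ for all $\lm$ in an interval of length at least $c(\alpha,\Gamma,d)>0$.
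\end{itemize}
\end{thm}

The next proposition shows that this covers all graphs in Theorem \ref{old}. It also covers, already in dimension $d=k$, all $k$-regular graphs in general position.

\begin{propn}\label{crit}
Let $\Gamma$ be a distance graph with vertices in $\R^d$.
\begin{itemize}
\item[(a)] If $\Gamma$ is proper $k$-degenerate and $d\geq k+1$, then $\Gamma$ is free in $\R^d$.
\item[(b)] If the edges at each vertex are linearly independent, then $\Gamma$ is free in $\R^d$, except possibly when $d=2$ and $\Gamma$ is a triangle or a parallelogram.
\end{itemize}
\end{propn}

As a distance graph, a parallelogram is isometric to the product of two edges. So Theorem \ref{main} applies to every graph in (b).

\begin{cor}\label{simp}
Conclusions (i) and (ii) hold for the complete graph on any $d+1$ affinely independent points of $\R^d$. They hold for the complete graph on the vertices of a product of non-degenerate simplices of dimensions $k_1,\dots,k_r$ whenever $d\geq\sum\max(k_i,2)$.
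\end{cor}

When each vertex is to be placed in a set of its own, we obtain a complete characterization.

\begin{thm}\label{part}
A distance graph $\Gamma$ is free in $\R^d$ if and only if the following holds: for any $A_0,\dots,A_n\subseteq\R^d$ of positive lower Banach density, $A_0\times\dots\times A_n$ contains an isometric copy of $\lm\cdot\Gamma$ for all large $\lm$.
\end{thm}

\noindent\underline{\bf Examples}
\begin{enumerate}
\item[1.] A triangle is not free in $\R^2=\C$, since each orientation forces a complex linear relation. It therefore needs an additional argument.
\item[2.] Every complete bipartite graph with unit edges is free in $\R^4$, since its vertices can move independently on two orthogonal circles. Thus free graphs in a fixed dimension can have any degeneracy.
\item[3.] Products of paths and triangles satisfy (i) and (ii) in the plane. These include the hypercubes of \cite{KP} and grids of every dimension.
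\end{enumerate}

\noindent\emph{Remark on sharpness and on what remains open.}
The dimension in Corollary \ref{simp} is optimal when all $k_i\geq2$, as the configuration does not fit in a smaller space. The example in \cite{LM} showing that Theorem \ref{old} can fail for $d=k$ forces a three-term progression, so it is not free.

We do not characterize the non-free graphs that satisfy (i). For rigid configurations it is necessary to lie on a sphere \cite{G}, but our method does not decide the rigid square in the plane. Also, since we argue by compactness, we obtain no explicit value for the constant in (ii).

\noindent\emph{Remark on the method.}
We use semiclassical measures \cite{Ge}, in the spirit of the trilinear compensated compactness of Joly, M\'etivier and Rauch \cite{JMR}. Reducing a smoothing estimate to an equation for measurable frequency functions is a strategy used by Christ \cite{C} and by Christ, Durcik and Roos \cite{CDR}. Here the reduction is driven by an induction on the number of vertices, and the equation is solved using its invariance under rigid motions. The frequency decomposition in Section \ref{tri} is modelled on that of the bilinear Hilbert transform \cite{LT}. The use of multiple recurrence in Section \ref{proofs} follows \cite{FKW}.

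\section{A Counting Function and Weak Continuity}

We write $e(s)=e^{2\pi is}$, and $\wto$ denotes weak-$*$ convergence in $L^\infty$. The \emph{spectrum} of a function is the support of its Fourier transform.

\begin{defn}[Counting function]
A \emph{pattern} is a compactly supported probability measure $\rho$ on $(\R^d)^{n+1}$. For $f=(f_0,\dots,f_n)$ let
\[T_\rho(f)(\lm)=\iint\prod_{j=0}^nf_j(z+\lm y_j)\,dz\,d\rho(y).\]
We call $\rho$ \emph{stable} if, for each ball $B$, the functions $T_\rho(f)$ with $|f_j|\leq1_B$ are equicontinuous at $\lm=1$. By rescaling, they are then equicontinuous at every $\lm>0$.
\end{defn}

A \emph{family} is a bounded real analytic map $\gamma=(\gamma_0,\dots,\gamma_n):\Omega\to(\R^d)^{n+1}$ with $\gamma_i\not\equiv\gamma_j$ for $i\neq j$. Here $\Omega$ is an open unit cube, or a point. The set $\Omega_0$ on which the $\gamma_j$ are distinct is open and has full measure. Let
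\[M=\R^d\times SO(d)\times\Omega,\qquad x_j(m)=z+U\gamma_j(t)\quad\text{for }m=(z,U,t),\]
with measure $dm=dz\,dU\,dt$. Each $x_j$ pushes $dm$ forward to Lebesgue measure. Since $M$ is connected, an analytic function that vanishes on a set of positive measure vanishes identically. Let $\rho_\gamma$ be the law of $(U\gamma_j(t))_j$.

The family is \emph{free} if $\sum\xi_j\cdot x_j$ is constant on $M$ only when all $\xi_j=0$. Averaging over $U$ at $z=0$ shows that such a constant must be zero. The family is \emph{weakly continuous} if
\[f_j^\nu\wto f_j\text{ on $\R^d$ for all }j\quad\Longrightarrow\quad\prod_jf_j^\nu(x_j)\wto\prod_jf_j(x_j)\text{ on }M.\]

\begin{lem}\label{fam}
$\Gamma$ is free in $\R^d$ if and only if some free family takes its values in $S_\Gamma$.
\end{lem}

\begin{proof}
The compact algebraic set $S_\Gamma\cap\{x_0=0\}$ is a finite union of analytic images of open cubes and points \cite[Proposition 2.9.10]{BCR}. If none of these maps is a free family, then each image, together with all its translates by $\R^d$, lies in a proper subspace. These subspaces cover $S_\Gamma$. Conversely, for a free family each non-zero linear form in $(x_j)$ vanishes only on a null subset of $M$.
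\end{proof}

Our results rest on the next two propositions, proved in Sections \ref{wcsec} and \ref{tri}.

\begin{propn}[Weak continuity]\label{wc}
Every free family is weakly continuous.
\end{propn}

\begin{propn}[Planar triangles]\label{triprop}
If $d=2$ and $\gamma$ consists of three fixed non-collinear points, then $\rho_\gamma$ is stable.
\end{propn}

\begin{cor}\label{stab}
If $\gamma$ is a free family, then $\rho_\gamma$ is stable.
\end{cor}

\begin{proof}
Let $\lm_\nu\to1$ and $|f_j^\nu|\leq1_B$. Along a subsequence $f_j^\nu\wto f_j$, and then also $f_j^\nu(\lm_\nu\,\cdot)\wto f_j$. We have $T_{\rho_\gamma}(f)(\lm)=\lm^d\int_M\prod f_j(\lm x_j)\,dm$. By Proposition \ref{wc}, both $T_{\rho_\gamma}(f^\nu)(\lm_\nu)$ and $T_{\rho_\gamma}(f^\nu)(1)$ therefore tend to $T_{\rho_\gamma}(f)(1)$.
\end{proof}

\begin{lem}\label{prod}
If $y'$ and $y''$ are independent and their laws are stable patterns, then the law of $(y'_a+y''_b)_{a,b}$ is stable. Stability is also preserved by omitting points, and by embedding $\R^d$ in a larger Euclidean space.
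\end{lem}

\begin{proof}
Dilate $y'$ and $y''$ by separate parameters $\lm',\lm''\in[1/2,2]$. For fixed $y''$ and $\lm''$, the functions $\prod_bf_{a,b}(\cdot+\lm''y''_b)$ are bounded by the indicator of a fixed ball. So the count is equicontinuous in $\lm'$, uniformly in $\lm''$. The same holds with the roles exchanged, which proves the first claim. For the second, take the omitted functions to be the indicator of a large ball. The third follows from Fubini's theorem.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{part}}\label{proofs}

We use two forms of the multidimensional Szemer\'edi theorem \cite{FK}. First, for each $\beta>0$ there is $N$ such that every subset of $\{1,\dots,N\}^n$ of density at least $\beta$ contains a set $\{k,k+le_1,\dots,k+le_n\}$ with $l\geq1$. Second, let $\sigma_1,\dots,\sigma_n$ be commuting invertible maps preserving a probability measure $\mathbb P$, and let $\mathbb P(E)>0$. Then the averages of
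\begin{equation}\label{al}
a_l=\mathbb P(E\cap\sigma_1^{-l}E\cap\dots\cap\sigma_n^{-l}E)
\end{equation}
over $1\leq l\leq N$ have positive lower limit. By \cite{A}, the averages over any sequence of intervals with lengths tending to infinity converge to one and the same limit. Hence $\{l:a_l\geq c\}$ has bounded gaps for some $c>0$.

\begin{propn}\label{dens}
Let $\rho$ be stable. If $\delta^*(A)>0$, then $T_\rho(1_A,\dots,1_A)(\lm)>0$ for all large $\lm$. If $A\subseteq[0,1]^d$ and $|A|\geq\alpha$, the same holds on an interval of length at least $c(\alpha,\rho)>0$.
\end{propn}

\begin{proof}
We may assume that $A$ is Borel and, by translating $z$, that $y_0=0$.

For the first claim choose cubes $Q_\nu$ with sides tending to infinity on which the density of $A$ tends to $\delta^*(A)$. Put
\[F_\nu(\lm)=\frac1{|Q_\nu|}\int_{Q_\nu}\int\prod_j1_A(z+\lm y_j)\,d\rho(y)\,dz.\]
Tile $Q_\nu$, up to a boundary layer, by cubes of side $\lm$, and rescale each to a unit cube. Stability then gives, for each $\VE>0$, an $\eta>0$ independent of $\lm$ such that
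\begin{equation}\label{logc}
\limsup_\nu|F_\nu(\lm')-F_\nu(\lm)|\leq\VE\quad\text{whenever }|\lm'/\lm-1|\leq\eta.
\end{equation}

Take $z$ uniform in $Q_\nu$ and $y$ with law $\rho$, and consider the law of $(1_A(z+\sum k_jy_j))_{k\in\Z^n}$. Along a subsequence these laws converge to a measure $\mathbb P$ on $\{0,1\}^{\Z^n}$ that is invariant under the coordinate shifts $\sigma_j$. Let $E$ be the event that the entry at the origin is $1$. Then $\mathbb P(E)=\delta^*(A)$ and $F_\nu(l)\to a_l$ for all integers $l\geq1$.

Take $c$ as after (\ref{al}), and $\VE=c/2$. For every large $\lm$ there is an $l$ with $a_l\geq c$ and $|l/\lm-1|\leq\eta$. By (\ref{logc}), $\liminf_\nu F_\nu(\lm)\geq c/2$.

For the second claim take $N$ corresponding to $\beta=3^{-d}\alpha/2$. Choose $\lm_1>0$ with $\lm_1|\sum k_jy_j|\leq1$ for all $k\in\{1,\dots,N\}^n$ and all $y$ in the support of $\rho$. For each such $y$, the density of $\{k:z+\lm_1\sum k_jy_j\in A\}$ has mean at least $2\beta$ over $z\in[-1,2]^d$. So it is at least $\beta$ on a set of $z$ of measure at least $\alpha/2$. It follows that
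\[N^n\sum_{l=1}^NT_\rho(1_A,\dots,1_A)(l\lm_1)\geq\alpha/2.\]
Equicontinuity at the finitely many points $l\lm_1$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{simp}]
A triangle is free when $d\geq3$, by Proposition \ref{crit}(b). So Lemma \ref{fam}, Corollary \ref{stab} and Proposition \ref{triprop} give each factor a stable, rotation invariant pattern that is almost surely an isometric copy of that factor. Lemma \ref{prod} then gives a stable pattern supported on $S_\Gamma$. Its entries are almost surely distinct, because the difference of two distinct vertices of one factor has a non-atomic law and is independent of the other factors. Now apply Proposition \ref{dens}.

For Corollary \ref{simp}, the $i$th simplex has a stable pattern in dimension $\max(k_i,2)$, by Propositions \ref{crit}(b) and \ref{triprop}. Place these patterns in mutually orthogonal subspaces of $\R^d$, and apply Lemma \ref{prod} and Proposition \ref{dens}.
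\end{proof}

\begin{proof}[Proof of Theorem \ref{part}]
Suppose that $\Gamma$ is free, take a free family in $S_\Gamma$, and let $\lm_\nu\to\infty$. Along a subsequence $1_{A_j}(\lm_\nu\,\cdot)\wto f_j$, with $f_j\geq\delta_*(A_j)>0$. By Proposition \ref{wc}, $\prod1_{A_j}(\lm_\nu x_j)$ has a non-zero weak limit. So it is eventually positive on a set of positive measure. Thus every sequence tending to infinity contains a scale at which a copy exists.

If $\Gamma$ is not free, then $S_\Gamma$ is covered by the kernels of finitely many non-zero forms $\ell_a(x)=\sum_j\xi_j^a\cdot x_j$. Choose $y$ with $\ell_a(y)\notin\Z$ for all $a$. The Bohr sets
\[A_j=\{x\in\R^d:\dist(\xi_j^a\cdot(x-y_j),\Z)<\VE\text{ for all }a\}\]
have positive lower Banach density. For small $\VE$, no $\ell_a$ has a zero in $\prod A_j$. So this product misses $\lm S_\Gamma$ for every $\lm$.
\end{proof}

\section{Proof of Proposition \ref{wc}}\label{wcsec}

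We induct on $n$. Put $p=(d+1)/d<2$.

\begin{lem}\label{two}
Families with $n\leq1$ are weakly continuous. Moreover, for any family, any $i\neq j$ and any compact $K\subseteq\Omega_0$,
\begin{equation}\label{imp}
\int_{\{t\in K\}}|f(x_i)g(x_j)|\,dm\leq C_K\|f\|_p\|g\|_p.
\end{equation}
\end{lem}

\begin{proof}
Estimate (\ref{imp}) is the $L^{(d+1)/d}\to L^{d+1}$ bound for spherical averages \cite{L}. The case $n=0$ is trivial. For $n=1$, test against $\chi_1(x_0)\chi(U,t)$ with $\chi_1,\chi$ smooth and compactly supported; such products span a dense subspace of $L^1(M)$. For fixed $t\in\Omega_0$ we obtain $\int\chi_1f_0^\nu\,(f_1^\nu*\omega_t)$, where $\omega_t$ is a smooth density on a sphere. Since $\widehat{\omega_t}$ vanishes at infinity, convolution with $\omega_t$ is locally compact on $L^2$. Hence these integrals converge to the right limit, and dominated convergence in $t$ applies.
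\end{proof}

In the next two subsections the family need not be free. We assume only that
\begin{equation}\tag{H}
\text{$n\geq2$, and omitting any one index leaves a weakly continuous family.}
\end{equation}

\subsection{Oscillation at a single scale}

\begin{lem}\label{res}
Assume (H). Let $K_0,\dots,K_n\subseteq\R^d$ be compact and $R_\nu\to\infty$. Let $f_j^\nu$ be uniformly bounded, with spectrum in $R_\nu K_j$. Suppose that $\prod f_j^\nu(x_j)$ does not tend weakly to zero. Then there are Borel maps $\xi_j:\R^d\to K_j$ such that the one-form $\sum\xi_j(x_j)\cdot dx_j$ vanishes at every point of a subset of $M$ of positive measure.
\end{lem}

\begin{proof}
\emph{Step 1: limits.} Write $\tau_hf^\nu(x)=f^\nu(x+h/R_\nu)$. By Bernstein's inequality this is Lipschitz in $h$, uniformly in $x$ and $\nu$. Passing to a subsequence, we may assume that
\[\prod_j\tau_{h_j}f_j^\nu(x_j)\wto\Phi_m(h_0,\dots,h_n),\qquad(\tau_hf_j^\nu\,\overline{f_j^\nu})(x)\wto\Psi_{j,x}(h)\]
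for all shifts. Here $\Phi_m$ and $\Psi_{j,x}$ are Lipschitz functions, and $\Phi_m(0)\neq0$ on a set of positive measure.

Translations tending to zero do not affect weak limits, so $\tau_hf_j^\nu\,\overline{\tau_{h'}f_j^\nu}\wto\Psi_{j,x}(h-h')$. Hence $\Psi_{j,x}$ is positive definite for almost every $x$. By Bochner's theorem,
\[\Psi_{j,x}(h)=\int e(h\cdot\xi)\,d\mu_{j,x}(\xi)\]
for a Borel family of finite positive measures $\mu_{j,x}$. They are supported in $K_j$, because $\int\phi(h)\tau_hf_j^\nu\,dh=0$ whenever $\check\phi\in C_c^\infty(\R^d\setminus K_j)$.

Let $W_m$ be the image of the differential of $x=(x_0,\dots,x_n)$ at $m$. We claim that, for almost every $m$,
\begin{equation}\label{inv}
\Phi_m(h+w)=\Phi_m(h)\quad\text{for all }h\in(\R^d)^{n+1},\ w\in W_m.
\end{equation}
Let $Y$ be a smooth compactly supported vector field on $M$. Composing $\prod\tau_{h_j}f_j^\nu(x_j)$ with the flow of $Y$ at time $1/R_\nu$ does not change its weak limit. By Taylor's theorem and Bernstein's inequality, the composition equals
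\[\prod_jf_j^\nu\bigl(x_j+(h_j+Yx_j)/R_\nu\bigr)+O(1/R_\nu).\]
Approximating $Yx$ uniformly by simple functions, we see that this tends weakly to $\Phi_m(h+Yx(m))$. Countably many choices of $Y$ and $h$ give (\ref{inv}).

\emph{Step 2: a bounded multilinear form.} For fixed $m$ write $\mu_j=\mu_{j,x_j(m)}$. Define a linear functional $L$ on trigonometric polynomials in $(\xi_0,\dots,\xi_n)$ by sending $e(\sum h_j\cdot\xi_j)$ to $\Phi_m(h)$. For almost every $m$ and every index $l$,
\begin{equation}\label{cs}
|L(a\otimes b)|\leq\|a\|_{L^2(\bigotimes_{j\neq l}\mu_j)}\|b\|_{L^2(\mu_l)}
\end{equation}
for all $a=\sum_ha_he(\sum_{j\neq l}h_j\cdot\xi_j)$ and $b=\sum_kb_ke(k\cdot\xi_l)$. To see this, put
\[F^\nu=\sum_ha_h\prod_{j\neq l}\tau_{h_j}f_j^\nu(x_j),\qquad G^\nu=\sum_kb_k\,\tau_kf_l^\nu(x_l).\]
Then $F^\nu G^\nu\wto L(a\otimes b)$ and $|G^\nu|^2\wto\|b\|^2$. Expanding the square and using (H) gives $|F^\nu|^2\wto\|a\|^2$. So (\ref{cs}) holds almost everywhere by the Cauchy--Schwarz inequality. Taking rational frequencies and coefficients, and then using continuity, makes the null set independent of $a$ and $b$.

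Trigonometric polynomials are dense in these $L^2$ spaces. So $L$ extends to a bounded multilinear form on $\prod L^2(\mu_j)$. By (\ref{inv}), for $w\in W_m$ it is unchanged when, for all $j$, the $j$th argument is multiplied by $e(w_j\cdot\xi_j)$.

\emph{Step 3: only atoms contribute.} Fix $i$, and fix $l\neq i$. For $t\in\Omega_0$, let $X_t$ be the first element of a fixed basis of the skew-symmetric matrices with $X_t(\gamma_i(t)-\gamma_l(t))\neq0$. Put $w_j=UX_t(\gamma_j(t)-\gamma_l(t))$. This is an infinitesimal rotation about $x_l$, so $w\in W_m$ and $w_l=0$.

Given $t$ and $x_i$, the direction of $w_i$ is uniformly distributed. By Fubini's theorem, for almost every $m$ the set
\[\{(\xi,\xi'):\xi\neq\xi',\ (\xi-\xi')\cdot w_i=0\}\]
is $\mu_i\times\mu_i$-null. So the non-atomic part of $\mu_i$ gives no mass to any hyperplane orthogonal to $w_i$.

By (\ref{cs}), for $b\in L^2(\mu_l)$ the functional $a\mapsto L(a\otimes b)$ is integration against some $\kappa\in L^2(\bigotimes_{j\neq l}\mu_j)$. Invariance under the multiples of $w$ shows that $\kappa=0$ almost everywhere outside $\{\sum_{j\neq l}w_j\cdot\xi_j=0\}$. By Fubini's theorem again, $\kappa=0$ almost everywhere on the set where $\xi_i$ is not an atom of $\mu_i$. Thus $L$ is unchanged if its $i$th argument is restricted to the atoms of $\mu_i$.

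This holds for every $i$. So if $\Phi_m(0)=L(1,\dots,1)\neq0$, there are atoms $\xi_j$ of $\mu_j$ with $L(1_{\{\xi_0\}},\dots,1_{\{\xi_n\}})\neq0$. Invariance then forces $\sum w_j\cdot\xi_j=0$ for all $w\in W_m$.

Finally, the Borel set $\{(x,\xi):\mu_{j,x}(\{\xi\})>0\}$ has countable sections. By the Lusin--Novikov theorem \cite[Theorem 18.10]{Ke}, it is covered by countably many graphs of Borel maps $\R^d\to K_j$. Some choice of one map for each $j$ works on a set of positive measure.
\end{proof}

\subsection{A functional equation}

\begin{lem}\label{fe}
Assume (H). Let $\phi_j:\R^d\to\R$ be Borel functions with $\sum\phi_j(x_j)=0$ on a set $S\subseteq M$ of positive measure. Then there are polynomials $P_j$ such that $\phi_j(x_j)=P_j(x_j)$ for all $j$ on a subset of $S$ of positive measure.
\end{lem}

\begin{proof}
Since $S$ may be shrunk repeatedly, it suffices to treat one index at a time. We may assume that $S$ is a Borel subset of a compact set on which $t\in\Omega_0$.

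\emph{Step 1: a tail inequality.} Let $r_j(x)=\iint1_S(x-U\gamma_j(t),U,t)\,dU\,dt$ be the density of $x_j$ on $S$. Fix a small $c>0$. Cycle through the indices $j$ infinitely often, each time deleting from $S$ the points with $0<r_j(x_j)<c$ and updating the densities. For each $j$, a fibre of $x_j$ is deleted at most once, so the total loss of measure is $O(c)$. After this, and after removing a null set, we have $|S|>0$ and bounded sets $E_j$ with
\[x_j(S)\subseteq E_j,\qquad c\leq r_j\leq1\text{ on }E_j.\]

Consider tuples $\psi=(\psi_j)$ of measurable functions $\psi_j:E_j\to\R$, modulo null sets, with the topology of convergence in measure. For $a\geq0$ put
\[D_\psi(a)=\bigl|\{m\in S:\max_j|\psi_j(x_j)|>a\}\bigr|,\qquad\delta(\psi)=\Bigl|\Bigl\{m\in S:\sum_j\psi_j(x_j)\neq0\Bigr\}\Bigr|.\]
Let $\V=\{\psi:\delta(\psi)=0\}$ and $\dist(\psi,\psi')=D_{\psi-\psi'}(0)$.

If $n+1$ numbers sum to zero and one exceeds $na$ in modulus, then two exceed $a$ in modulus. Also $|\{x\in E_j:|\psi_j(x)|>a\}|\leq D_\psi(a)/c$. So (\ref{imp}) gives $D_\psi(na)\leq CD_\psi(a)^{2/p}+\delta(\psi)$. As $p<2$, there is $\eta>0$ such that
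\begin{equation}\label{tail}
D_\psi(a)\leq\eta\quad\Longrightarrow\quad D_\psi(na)\leq\tfrac12D_\psi(a)+\delta(\psi).
\end{equation}
Taking $a=0$, we obtain
\begin{equation}\label{gap}
v,v'\in\V,\quad\dist(v,v')\leq\eta\quad\Longrightarrow\quad v=v'.
\end{equation}

\emph{Step 2: if $D_{\psi^\nu}(1)\leq\eta$ and $\delta(\psi^\nu)\to0$, then a subsequence of $\psi^\nu$ converges to an element of $\V$.}
By (\ref{tail}), $D_{\psi^\nu}(n^k)\leq2^{-k}\eta+2\delta(\psi^\nu)$, so the sequence is tight. By the fundamental theorem on Young measures \cite{Ba}, along a subsequence $e(s\psi_j^\nu)\wto\kappa_j(\cdot,s)$ on $E_j$ for all $s\in\R$. Here $\kappa_j(x,\cdot)$ is the characteristic function of a probability measure on $\R$. If these measures are almost everywhere point masses, then $\psi_j^\nu$ converges in measure.

We have $e(-s\psi_i^\nu(x_i))=\prod_{j\neq i}e(s\psi_j^\nu(x_j))$ on $S$, outside a set of measure $\delta(\psi^\nu)$. Therefore (H) gives
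\[|\kappa_i(x_i,s)|=\prod_{j\neq i}|\kappa_j(x_j,s)|\]
for almost every $m\in S$ and all $i$ and $s$. Multiplying over $i$, we see that $G(s)=\prod_j|\kappa_j(x_j,s)|$ satisfies $G=G^n$. Since $n\geq2$ and $G(0)=1$, continuity gives $G\equiv1$. So the measures are point masses. The limit in measure lies in $\V$ because $\delta(\psi^\nu)\to0$.

In particular, the Hausdorff topological vector space $\V$ is locally compact, and hence finite dimensional.

\emph{Step 3: if $\delta(\psi^\nu)\to0$, then $\dist(\psi^\nu,\V)\to0$.}
Fix $0<\VE\leq\eta/2$. Let $N(\psi)=\min\{a\geq0:D_\psi(a)\leq\VE\}$, which is homogeneous in $\psi$, and let $N_\nu=\inf_{v\in\V}N(\psi^\nu-v)$.

Suppose that $N_\nu>0$ for infinitely many $\nu$. For these, choose $v^\nu\in\V$ with $N(\psi^\nu-v^\nu)\leq2N_\nu$, and put $\theta^\nu=(\psi^\nu-v^\nu)/(2N_\nu)$. By Step 2 a subsequence tends to some $\theta\in\V$, so $N(\theta^\nu-\theta)\to0$ along it. But $N(\theta^\nu-\theta)\geq1/2$ by the definition of $N_\nu$. Hence $N_\nu=0$ for all large $\nu$.

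For such $\nu$, choose $v^k\in\V$ with $N(\psi^\nu-v^k)\leq1/(2k)$. Then $D_{v^k-v^1}(1)\leq\eta$, so by Step 2 a subsequence of $v^k$ tends to some $v\in\V$. It follows that $D_{\psi^\nu-v}(a)\leq\VE$ for every $a>0$. That is, $\dist(\psi^\nu,v)\leq\VE$.

\emph{Step 4: rigid motions act on $\V$.}
An orientation preserving rigid motion $g$ acts on $M$, preserving $dm$, with $x_j(gm)=gx_j(m)$. For $v\in\V$, extend $v_j$ by zero and put $v_j^g(x)=v_j(gx)$ for $x\in E_j$. Then $\delta(v^g)\leq|S\setminus g^{-1}S|$, which tends to zero as $g\to\mathrm{id}$.

By Step 3 and (\ref{gap}), for $g$ near the identity and every $v\in\V$ there is a unique $\pi(g)v\in\V$ with $\dist(v^g,\pi(g)v)\leq\eta/4$. Moreover, this distance tends to zero as $g\to\mathrm{id}$, uniformly in $v$. By (\ref{gap}), $\pi(g)$ is linear. We also have
\[\dist\bigl((\pi(g)v)^{g'},v^{gg'}\bigr)\leq\dist(\pi(g)v,v^g)+|S\setminus g'^{-1}S|,\]
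so (\ref{gap}) gives $\pi(gg')=\pi(g')\pi(g)$ near the identity. Finally, $v^g\to v$ in measure, so $\pi(g)\to I$ as $g\to\mathrm{id}$.

For translations by small $h$, taking logarithms now gives $\pi(h)=\exp Z(h)$. Here $Z:\R^d\to\operatorname{End}(\V)$ is linear and has commuting values. After simultaneous triangularization, the eigenvalues of $Z(h)$ are complex valued linear forms $\ell_a(h)$. For rotations $U$ near the identity, $Z(Uh)$ is conjugate to $Z(h)$. So the analytic function $U\mapsto\ell_a(Uh)$ takes finitely many values near the identity, and is therefore constant on $SO(d)$. Its mean is zero. Thus $Z(h)$ is nilpotent, and $\pi(h)$ is a polynomial in $h$.

Regard $\phi$ as an element of $\V$, and write $\pi(h)\phi=\sum_\alpha h^\alpha v^{(\alpha)}$. For each small $h$, a set of $m\in S$ of measure at least $|S|/2$ satisfies
\[x_j+h\in E_j\quad\text{and}\quad\phi_j(x_j+h)=\sum_\alpha h^\alpha v_j^{(\alpha)}(x_j).\]
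By Fubini's theorem, some $m$ satisfies this for a set of $h$ of positive measure. So $\phi_j$ agrees with a polynomial on a set $F\subseteq E_j$ with $|F|>0$. The set $\{m\in S:x_j\in F\}$ has measure at least $c|F|$.
\end{proof}

Call a tuple of polynomial maps $P_j:\R^d\to\R^d$ a \emph{resonance} if $\sum P_j(x_j)\cdot dx_j=0$ on all of $M$. Resonances form a vector space that is invariant under simultaneous translation. It is therefore invariant under partial differentiation.

\begin{cor}\label{single}
Under the hypotheses of Lemma \ref{res}, there are a resonance $(P_j)$ and a point $m$ with $P_j(x_j(m))\in K_j$ for all $j$.
\end{cor}

\begin{proof}
Evaluating the one-form of Lemma \ref{res} on translations gives $\sum\xi_j(x_j)=0$ on a set of positive measure. Apply Lemma \ref{fe} to each coordinate in turn. On a smaller set of positive measure we get $\xi_j(x_j)=P_j(x_j)$, with $P_j$ polynomial. The analytic form $\sum P_j(x_j)\cdot dx_j$ vanishes on that set, and hence everywhere.
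\end{proof}

\subsection{Summing over scales}

Let $\gamma$ be free, with $n\geq2$. Its subfamilies are free, so (H) holds by induction. A non-zero resonance could be differentiated to give a non-zero constant one, which freeness forbids. By Corollary \ref{single}, for uniformly bounded $f_j^\nu$ with spectra in $R_\nu K_j$,
\begin{equation}\label{null}
\prod_jf_j^\nu(x_j)\wto0\quad\text{whenever some $K_i$ omits the origin.}
\end{equation}

Let $\Lambda(f)=\int_M\prod f_j(x_j)\,\chi(U,t)\,dm$, where $\chi$ is continuous and compactly supported in $SO(d)\times\Omega_0$. As in Lemma \ref{two}, and since $\gamma$ is bounded, it suffices to prove that $\Lambda(f^\nu)\to\Lambda(f)$ when $f_j^\nu\wto f_j$ and $|f_j^\nu|\leq1_B$ for a fixed ball $B$.

Let $\Pi_k$ be the Fourier multiplier with symbol $\varphi(2^{-k}\xi)$. Here $\varphi$ is smooth, equals $1$ for $|\xi|\leq1$, and vanishes for $|\xi|\geq2$. If $|f_j|\leq1_B$ and $k\geq0$, then
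\begin{equation}\label{dom}
|\Pi_kf_j(x)|\leq C(1+|x|)^{-d-1}.
\end{equation}
By dominated convergence, $\Lambda(\Pi_kf)\to\Lambda(f)$ as $k\to\infty$, and $\Lambda(\Pi_kf^\nu)\to\Lambda(\Pi_kf)$ for fixed $k$. It therefore suffices to show that
\begin{equation}\label{sum}
\sum_{k>k_0}|\Lambda(\Pi_kf)-\Lambda(\Pi_{k-1}f)|\to0\quad\text{as }k_0\to\infty,
\end{equation}
uniformly for $|f_j|\leq1_B$.

Fix an integer $b$ with $2^b>4n$. Integration in $z$ shows that $\Lambda$ vanishes if one argument has spectrum in $|\xi|\geq2^{k-1}$ and all others have spectrum in $|\xi|\leq2^{k-b+1}$. Telescoping twice, we can thus write $\Lambda(\Pi_kf)-\Lambda(\Pi_{k-1}f)$ as a sum of $n(n+1)$ terms $\mathcal B(f_i,f_j)$ with $i\neq j$. Here $\mathcal B(u,v)$ is $\Lambda$ evaluated with
\begin{itemize}
\item $(\Pi_k-\Pi_{k-1})u$ in position $i$;
\item $(\Pi_{k'}-\Pi_{k-b})v$ in position $j$, where $k'\in\{k-1,k\}$;
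\item one of $\Pi_kf_l$, $\Pi_{k-1}f_l$, $\Pi_{k-b}f_l$ in each other position $l$.
\end{itemize}
There is at least one other position, so (\ref{dom}) supplies a fixed integrable majorant. Applying (\ref{null}) to nearly extremal sequences, we obtain
\[|\mathcal B(u,v)|\leq\VE_k\|u\|_\infty\|v\|_\infty,\]
where $\VE_k\to0$ independently of $f$. By (\ref{imp}) we also have $|\mathcal B(u,v)|\leq C\|u\|_p\|v\|_p$. Interpolation gives
\[|\mathcal B(u,v)|\leq C\VE_k^{1-p/2}\|u\|_2\|v\|_2.\]
Only the frequencies $2^{k-b}\leq|\xi|\leq2^{k+1}$ of $u$ and $v$ affect $\mathcal B$, and these annuli have bounded overlap. By Cauchy--Schwarz and Plancherel, the sum in (\ref{sum}) is at most $C\sup_{k>k_0}\VE_k^{1-p/2}$. This proves Proposition \ref{wc}.\qed

\section{Proof of Proposition \ref{triprop}}\label{tri}

Identify $\R^2$ with $\C$, so that $\xi\cdot x=\operatorname{Re}(\bar\xi x)$ and $x_j=z+uv_j$ with $|u|=1$. Hypothesis (H) holds by Lemma \ref{two}. Put $(c_0,c_1,c_2)=(v_1-v_2,\,v_2-v_0,\,v_0-v_1)$. Since the $v_j$ are distinct and not collinear,
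\[\sum c_j=\sum c_jv_j=0,\qquad\sum c_j\bar v_j\neq0,\qquad\sum c_jv_j^2\neq0.\]
The counting function is
\[T(f)(\lm)=\int_{|u|=1}N_f(\lm u)\,du,\qquad N_f(y)=\int\prod_jf_j(z+yv_j)\,dz.\]
For $\theta\in\C$, it is unchanged if every $f_j$ is multiplied by $e(\bar c_j\theta\cdot x)$. We first show that these modulations account for all resonances.

\begin{lem}\label{const}
Every resonance has the form $P_j\equiv\bar c_j\theta$ with $\theta\in\C$.
\end{lem}

\begin{proof}
The resonance equations are
\[\sum\overline{P_j(x_j)}=0,\qquad\operatorname{Im}\sum\overline{P_j(x_j)}\,uv_j=0.\]
For constants they say that $\sum\bar P_j=\sum\bar P_jv_j=0$, which gives the stated form. A non-constant resonance could be differentiated to give one of degree exactly one. The derivatives of the latter are constant resonances, so $\overline{P_j(x)}=c_j(ax+b\bar x)+\beta_j$. The first equation becomes $b\bar u\sum c_j\bar v_j+\sum\beta_j=0$ for all $u$, so $b=0$. The second becomes $\operatorname{Im}(au^2\sum c_jv_j^2+u\sum\beta_jv_j)=0$ for all $u$, so $a=0$. This is a contradiction.
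\end{proof}

For $q\in\Z^2\subseteq\C$, let $D(q,r)$ be the closed disc with centre $rq$ and radius $r$. Call $(q_0,q_1,q_2)$ \emph{admissible} if $10\leq|q_i-q_j|\leq C_1$ for all $i\neq j$. The constant $C_1$ depends only on the triangle and is chosen below.

\begin{lem}\label{piece}
Let $(q_j)$ be admissible, and let $g_j\in L^2$ have spectrum in $\bar c_jD(q_j,r)$. Then for $1/2\leq\lm\leq2$ and each $i$,
\[|T(g)(\lm)|\leq\VE(r)\,\|g_i\|_4\prod_{j\neq i}\|g_j\|_2,\]
where $\VE(r)\to0$ as $r\to\infty$, uniformly in $(q_j)$ and $\lm$.
\end{lem}

\begin{proof}
By scaling and modulation we may take $\lm=1$ and $q_0=0$, which leaves finitely many triples. We treat $i=0$; the other cases are the same. Let $T_0$ denote the form $T(\cdot)(1)$ with $z$ restricted to a unit square.

Let $\Theta_j$ be the multiplier with symbol $\varphi(\xi/(r\bar c_j)-q_j)$, so that $\Theta_jg_j=g_j$. The discs of radius $2$ about the $q_j$ are disjoint. So Corollary \ref{single} and Lemma \ref{const} give
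\[|T_0(\Theta_0h_0,\Theta_1h_1,\Theta_2h_2)|\leq o(1)\prod\|h_j\|_\infty\quad\text{as }r\to\infty,\]
for arbitrary bounded $h_j$. Restrict the kernel of $\Theta_j$ to the unit disc, and call the resulting operator $\Theta_j'$. This changes the kernel by $o(1)$ in $L^1$, so the same bound holds with $\Theta_j'$.

By (\ref{imp}), $T_0$ is bounded when one argument lies in $L^\infty$ and the other two lie in $L^{3/2}$. Moreover,
\[(\tfrac14,\tfrac12,\tfrac12)=\tfrac1{16}(0,0,0)+\tfrac9{16}(0,\tfrac23,\tfrac23)+\tfrac3{16}(\tfrac23,0,\tfrac23)+\tfrac3{16}(\tfrac23,\tfrac23,0).\]
Multilinear interpolation shows that on $L^4\times L^2\times L^2$ the form $T_0$ has norm $O(1)$, while its composition with the $\Theta_j'$ has norm $o(1)$. Both forms see their arguments only within a bounded distance of the square. Summing over unit squares with Cauchy--Schwarz gives the same two bounds for $T(\cdot)(1)$. The first bound allows us to replace $\Theta_j'$ by $\Theta_j$ in the second.
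\end{proof}

\begin{lem}\label{tree}
Let $\mu$ be a finite measure on $\C$ and let $\kappa>0$. For $r\in\kappa2^{\Z}$ and admissible $(q_j)$, let $w_1\geq w_2\geq w_3$ be the masses of the three discs $D(q_j,r)$. Then
\[\sum_r\sum_{(q_j)}w_1^{1/4}w_2\leq C\mu(\C)^{5/4}.\]
\end{lem}

\begin{proof}
By the one-third trick, there are finitely many dyadic grids such that each triple of discs lies in a grid square $Q$ of side comparable to $r$. Each square arises from $O(1)$ triples. Fix $s$ so that the descendants $Q''$ of $Q$ that lie $s$ generations below it have diameter less than $r$. The heaviest of them, $Q'$, misses at least one of the two heaviest discs. So $w_2\leq\mu(Q)-\mu(Q')$. Using $1-x\leq4(1-x^{1/4})$ on $[0,1]$, we get
\[w_1^{1/4}w_2\leq4\bigl(\mu(Q)^{5/4}-\mu(Q)\mu(Q')^{1/4}\bigr)\leq4\Bigl(\mu(Q)^{5/4}-\sum_{Q''}\mu(Q'')^{5/4}\Bigr).\]
The right side is non-negative for every square. Its sum over any finite range of generations of one grid telescopes to at most $4s\mu(\C)^{5/4}$.
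\end{proof}

We now prove the proposition. Let $|f_j|\leq1_B$. By mollifying and enlarging $B$, we may assume that the $f_j$ are smooth. With $\Pi_k$ acting in $y$,
\[N_f=\Pi_{k_0}N_f+\sum_{k>k_0}(\Pi_k-\Pi_{k-1})N_f,\]
and the series converges uniformly. Since $|N_f|\leq|B|$, the first term is Lipschitz with constant $O(2^{k_0})$. It suffices to show that the mean of the remaining sum over the circle $|y|=\lm$ tends to zero as $k_0\to\infty$, uniformly in $f$ and in $\lm\in[1/2,2]$.

By Fourier inversion,
\[N_f(y)=\int_{\xi_0+\xi_1+\xi_2=0}\prod_j\widehat{f_j}(\xi_j)\,e(y\cdot\zeta),\qquad\zeta=\sum_j\bar v_j\xi_j.\]
On the domain of integration we can write $\xi_j=\bar c_j(\theta+s\bar v_j)$ with $\theta,s\in\C$. Then $\zeta=s\,\overline{\sum c_jv_j^2}$. Hence $|\xi_i/\bar c_i-\xi_j/\bar c_j|$ is comparable to $|\zeta|$ for all $i\neq j$.

Let $\chi\geq0$ be smooth and supported in the unit disc, with $\sum_{q\in\Z^2}\chi(\cdot-q)=1$. For $r=\kappa2^k$ write $f_j=\sum_qf_{j,q}$, where $\widehat{f_{j,q}}(\xi)=\chi(\xi/(r\bar c_j)-q)\widehat{f_j}(\xi)$. Choose $\kappa$ small and then $C_1$ large. By the preceding paragraph, only admissible triples contribute:
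\[(\Pi_k-\Pi_{k-1})N_f=\sum_{(q_j)\text{ admissible}}(\Pi_k-\Pi_{k-1})N_{(f_{0,q_0},f_{1,q_1},f_{2,q_2})}.\]

Translating $N_g$ by $y'$ amounts to translating each $g_j$ by $y'v_j$, which preserves spectra and norms. The kernels of $\Pi_k-\Pi_{k-1}$ are bounded in $L^1$. So the bound of Lemma \ref{piece} applies, up to a constant, to the circular mean of each term.

Let $\mu$ be the sum over $j$ of the images of $|\widehat{f_j}|^2\,d\xi$ under $\xi\mapsto\xi/\bar c_j$. Then
\[\mu(\C)\leq3|B|,\qquad\|f_{j,q}\|_2^2\leq\mu(D(q,r)),\qquad\|f_{j,q}\|_\infty\leq C.\]
Put the $L^4$ norm on the function whose disc is heaviest. The circular mean of the corresponding term is then at most $C\VE(r)w_1^{1/4}w_2$. By Lemma \ref{tree}, the total over $k>k_0$ is at most $C|B|^{5/4}\sup_{k>k_0}\VE(\kappa2^k)$, which tends to zero.\qed

\section{Proof of Proposition \ref{crit}}

In both cases the differentials of the edge equations are independent at $(v_0,\dots,v_n)$, as one sees from the last vertex involved in a supposed dependence. So $S_\Gamma$ is an analytic manifold near this point. Its tangent vectors at $x$ are the \emph{flexes}: the tuples $w$ with $(w_i-w_j)\cdot(x_i-x_j)=0$ for all edges $ij$.

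Let $\gamma$ parametrize a small neighbourhood $\mathcal N$ in $S_\Gamma$ on which the vertices stay distinct and the independence hypotheses persist. By Lemma \ref{fam}, we are done if $\gamma$ is free. Otherwise there are $\xi_j$, not all zero, with
\begin{equation}\label{rel}
\sum\xi_j\cdot Ux_j=0\quad\text{for all }x\in\mathcal N,\ U\in SO(d).
\end{equation}

(a) Let $i$ be the last index with $\xi_i\neq0$. Put $w_j=0$ for $j<i$. Choose $w_i\neq0$ orthogonal to the at most $d-1$ edges joining $x_i$ to earlier vertices. Solving successively for the later $w_j$ gives a flex. Then (\ref{rel}) gives $\xi_i\cdot Uw_i=0$ for all $U$, which is impossible.

(b) If $d\geq3$, then $SO(d)$ spans all matrices. So (\ref{rel}) gives a non-trivial \emph{relation} $\sum a_jx_j=0$ on $\mathcal N$, with $a_j\in\R$. If $d=2$, it gives such a relation with $a_j\in\C$.

For an edge $ij$, choose $n_{ij}$ orthogonal to the other edges at $x_i$, with $n_{ij}\cdot(x_j-x_i)=1$. Setting $w_i=n_{ij}$, $w_j=-n_{ji}$ and all other entries zero defines a flex $w^{ij}$. Hence every relation satisfies
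\begin{equation}\label{edge}
a_in_{ij}=a_jn_{ji}.
\end{equation}
By connectedness, \emph{every non-trivial relation involves every vertex}. A vertex of degree less than $d$ would admit a flex that moves it alone. So $\Gamma$ is $d$-regular, and $(n_{ij})_j$ is the basis dual to the edges at $x_i$.

Suppose that $d=2$, so that $\Gamma$ is a cycle. If it is not a triangle, let $k,i,j,l$ be consecutive vertices. By (\ref{edge}), the quotient $(x_k-x_i)/(x_l-x_j)$ has constant argument modulo $\pi$. Its modulus is also constant, so it is constant on $\mathcal N$. This is a relation on four vertices with $a_k=-a_i$. Thus there are exactly four vertices. By (\ref{edge}) all relations are proportional, so the coefficients alternate in sign around the cycle. Hence $\Gamma$ is a parallelogram.

Suppose that $d\geq3$. Taking the inner product of (\ref{edge}) with $x_j-x_i$ gives $a_i=-a_j$. So $\Gamma$ is bipartite, and $n_{ij}=-n_{ji}$ on $\mathcal N$. Fix $x\in\mathcal N$, an edge $ij$, and another neighbour $k$ of $i$. The vectors $n_{kl}$ with $l\neq i$ span $(x_k-x_i)^\perp$, which contains $n_{ij}$. So $n_{kl}\cdot n_{ij}\neq0$ for some neighbour $l\neq i$ of $k$.

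Differentiate along $w^{kl}$. The derivative of $n_{ij}$ is $-(n_{ij}\cdot n_{kl})n_{ik}\neq0$. The derivative of $n_{ji}$ is zero unless $l$ is adjacent to $j$, and in that case it is a multiple of $n_{jl}$. Thus $l$ is adjacent to $j$ and $n_{ik}\parallel n_{jl}$. Letting $k$ vary, we find that the dual bases at $i$ and $j$ are termwise parallel. Hence $x_k-x_i\parallel x_l-x_j$, and by connectedness all vertices have the same $d$ edge directions.

The edge $x_l-x_k$ equals $(x_j-x_i)+\beta(x_k-x_i)$ for some real $\beta$. It must have one of those directions, so $\beta=0$. Every $x\in\mathcal N$ therefore satisfies one of finitely many equations $x_l-x_k-x_j+x_i=0$. By analyticity, one of them holds on all of $\mathcal N$. This relation involves four vertices, whereas a $d$-regular bipartite graph has at least $2d\geq6$. This contradiction completes the proof.\qed

\end{document}
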